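\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotically optimal navigation of arithmetic gates in $PU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Golden gates are generators of $p$-arithmetic unitary groups whose words cover $PU(n)$ at an almost optimal rate. The covering is proved by automorphic methods, which do not find the words. The known polynomial time algorithms exceed the optimal length by a factor of $7/3$ in $PU(2)$, and by larger factors in higher dimension. In this paper we bring this factor down to $1+O(1/n)$. For every prime $p$ and every $n\geq5$ we give a randomized polynomial time algorithm which approximates almost every element of $PU(n)$ within $\eps$ by an element of $U_n(\Z[i,1/p])$ of height $\eps^{-n-O(1)}$, where $\eps^{-n-1+o(1)}$ is necessary. This yields finite gate sets in which every unitary is compiled within a factor $1+O(1/n)$ of the counting bound, and nearly shortest paths in the associated Cayley graphs over $\F_q$. The results are unconditional and use no automorphic forms. They rest on lattice reduction in an indefinite unitary group, and on a single complex reflection which changes the denominator of a rational unitary matrix.
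\end{abstract}

\section{Introduction}

Lubotzky, Phillips and Sarnak \cite{LPS86,LPS88} put one $p$-arithmetic group to two uses: its congruence quotients are Ramanujan graphs, and its short words cover $PU(2)$ almost as well as any set of the same size. Sarnak \cite{Sar} observed that the second property makes its generators attractive as quantum gates. Such \emph{golden gates} were constructed for $PU(2)$ in \cite{Sar,PS}, for $PU(3)$ by Evra and Parzanchevski \cite{EP}, and for $PU(4)$ and $PU(8)$ by Dalal, Evra and Parzanchevski (see \cite{DEP}).

Three things are wanted of a gate set (see \cite[\S5]{LP}): short words should cover the group, a matrix in the generated group should be easy to write as a word, and given a target one should be able to \emph{find} an approximating word of almost minimal length. The first follows from Ramanujan or density theorems, and the second from the action on a Bruhat--Tits building. The third has been achieved only for special targets. In $PU(2)$, the algorithm of Ross and Selinger \cite{RS} is essentially optimal for diagonal matrices, under a heuristic on the distribution of primes. For a general element it loses a factor of $3$, which Stier \cite{St} reduced to $7/3$, following work of Carvalho Pinto and Petit on LPS graphs \cite{CP}. In $PU(3)$ the target is split in \cite{EP} into nine special elements, and the question of doing better is raised there. In $PU(n)$ such a splitting loses a factor of order $n$. Kliuchnikov's method of rounding Householder reflections \cite{Kl} loses a factor of at least about $8$, when length is measured as below.

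We show that the loss can be made to vanish as $n$ grows. Let $\OO=\Z[i]$, let $p$ be any prime, and put
\[
\Gamma_p=\left\{\gamma\in M_n(\OO[1/p])\,\middle|\,\gamma^*\gamma=I\right\},\qquad
H(\gamma)=\left[\OO^n:\OO^n\cap\gamma^{-1}\OO^n\right].
\]
We call $H$ the \emph{height}. Its logarithm plays the role of word length; for instance, the generators of \cite{EP} are, after scaling, elements of height $p$ or $p^2$. There are at most $X^{n-1+o(1)}$ elements of height at most $X$ (Lemma \ref{lem:height}). Since $\dim PU(n)=n^2-1$, approximating a typical target within $\eps$ requires
\begin{equation}\label{eq:lower}
H(\gamma)\geq\eps^{-(n+1)+o(1)}.
\end{equation}
Distances are measured by $d(g,h)=\min_{|z|=1}\|g-zh\|$, in the operator norm. Our main result is the following.

\begin{thm}\label{thm:main}
Fix $n\geq5$ and a prime $p$. There are randomized algorithms, running in expected time polynomial in $\log(1/\eps)$, which do the following for all small enough $\eps$.
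\begin{enumerate}
\item For every $g\in PU(n)$ outside a set whose measure tends to $0$ with $\eps$, find $\gamma\in\Gamma_p$ with
\[
d(\gamma,g)\leq\eps,\qquad H(\gamma)\leq\eps^{-(n+50)}.
\]
\item For every $g\in PU(n)$, find $\gamma\in\Gamma_p$ with $H(\gamma)\leq\eps^{-(n+50)}$ which is within $\eps$ of $g\cdot\diag(1,\ldots,1,z)$ for some $|z|=1$.
\item For every $g\in PU(n)$, find $\gamma\in\Gamma_p$ with $d(\gamma,g)\leq\eps$ and $H(\gamma)\leq\eps^{-(2n+100)}$.
\end{enumerate}
\end{thm}

By (2), every operation on $n-1$ levels is approximated at nearly optimal cost if one spare level is available. Part (3) is a constructive counterpart of the factor $2$ which spectral methods give for covering the whole group \cite{PS,EP}.

To pass from heights to circuits, consider the finite gate sets
\[
S_X=\left\{\gamma\in\Gamma_p\,\middle|\,H(\gamma)\leq X\right\}.
\]
These replace the generators of \cite{EP}, since arithmetic unitary groups cannot have class number one when $n>8$ \cite{MSG}. If $S\subset PU(n)$ is \emph{any} finite set with $|S|\geq 2$, and its words of length at most $\ell$ come within $\eps$ of half of $PU(n)$, then $\ell\log|S|\geq(n^2-1)\log(1/\eps)-O(1)$.

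\begin{thm}\label{thm:gates}
Fix $n\geq5$, a prime $p$, and $X$ large enough in terms of $n$ and $p$. In the following two cases a randomized algorithm finds, in expected time polynomial in $\log(1/\eps)$ and for all small enough $\eps$, a word in $S$ within $\eps$ of $g$ whose length $\ell$ satisfies
\[
\ell\log|S|\leq\left(1+\tfrac{70}{n}\right)(n^2-1)\log(1/\eps).
\]
\begin{enumerate}
\item $S=S_X$, and $g\in PU(n)$ lies outside a set whose measure tends to $0$ with $\eps$.
\item $S$ is an explicit finite subset of $\Gamma_p$ containing $S_X$, and $g\in PU(n)$ is arbitrary.
\end{enumerate}
\end{thm}

The method also applies to congruence quotients. For an odd prime $q$ let $G_q$ be the group of $g\in SL_n(\OO/q)$ with $g^*g=I$. It is $SL_n(\F_q)$ for $q\equiv1\pmod 4$ and $SU_n(\F_q)$ for $q\equiv3\pmod 4$, and lifting a typical element to $\Gamma_p$ requires height $q^{n+1-o(1)}$.

\begin{thm}\label{thm:finite}
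Fix $n\geq5$ and a prime $p$. For all but a proportion $o(1)$ of $g\in G_q$, as $q\to\infty$, a randomized algorithm finds in expected time polynomial in $\log q$ an element $\gamma\in\Gamma_p$ with
\[
\gamma\equiv g\pmod q,\qquad H(\gamma)\leq q^{n+67}.
\]
For fixed large $X$, it finds a path from $I$ to $g$ in the Cayley graph of $\Gamma_p\bmod q$ with respect to $S_X$, whose length satisfies $\ell\log|S_X|\leq(1+\frac{70}{n})\log|G_q|$.
\end{thm}

These theorems are proved in \S\ref{sec:final}. Let us state their limits. The dimension is fixed, and the degree of the polynomial running time depends on it. The constants are not optimized, and for no fixed $n$ do we reach the exponent in (\ref{eq:lower}) exactly. We prove nothing new for $PU(2)$ with its own gates, and we do not know whether the exceptional set in Theorem \ref{thm:main}(1) can be removed.

The first ingredient in the proofs shows that a prescribed denominator is hardly more expensive than an arbitrary one. Call a pair $A,C\in M_m(\OO)$ a \emph{regular frame} if, with $\delta=\det C$,
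\[
A^*A=C^*C,\qquad\det A=\overline\delta,\qquad\gcd(\delta,\overline\delta)=1,
\]
and the entries of the adjugate $\adj C$ have no common prime factor. Then $AC^{-1}$ is a rational unitary matrix with denominator $\delta$.

\begin{thm}\label{thm:denom}
Let $(A,C)$ be a regular frame. Let $\beta,\nu$ be positive integers such that $\beta,\nu,|\delta|^2$ are pairwise coprime, $\nu$ divides $\im\delta$, and
\begin{equation}\label{eq:size}
2\beta\,|\im\delta|\geq m\nu\,|\delta|^2\,\|C\|^2.
\end{equation}
Then one can find in expected polynomial time a matrix $\gamma\in SU(m+2)$, with entries in $\OO[1/\beta]$, such that
\[
H(\gamma)\leq\beta^2,\qquad\left\|\gamma-AC^{-1}\oplus I_2\right\|=\frac{2|\im\delta|}{|\delta|},\qquad\gamma\equiv AC^{-1}\oplus I_2\pmod\nu.
\]
\end{thm}

The second ingredient is that optimal approximations with \emph{unrestricted} denominators are easy to find. Passing to graphs identifies $U(m)$ with the variety of maximal isotropic subspaces of a split Hermitian form. This is a flag variety of $U(m,m)$, so lattice reduction applies to it.

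Let us outline the proof of Theorem \ref{thm:main}, ignoring factors $\eps^{o(1)}$. In \S\ref{sec:rational} we attach a lattice to $g\in SU(m)$ and $\eps$. If it has no short vector, reduction and a sieve give a regular frame with $\|C\|\approx\eps^{-1/2}$ and $\|AC^{-1}-g\|\approx\eps$. For every $g$, the lattice of $e^{i\theta}g$ has no short vector for most $\theta$. In \S\ref{sec:spare} we apply Theorem \ref{thm:denom} with $\beta$ a power of $p$:
\[
g\ \leadsto\ AC^{-1},\ |\delta|^2\approx\eps^{-m}\ \leadsto\ \gamma\approx g\oplus I_2,\ H(\gamma)\approx\eps^{-(m+4)}\ \leadsto\ \text{a word in }S_X.
\]
In \S\ref{sec:final} a bounded number of reflections frees the two extra coordinates. Their approximation is wasteful, but its cost does not grow with $n$.

Several ideas are borrowed. Replacing an arbitrary norm by a prime power, through a linear congruence followed by a sum of squares, is the strategy of Kohel, Lauter, Petit and Tignol for quaternion ideals \cite{KLPT}; see also \cite{PLQ,Sard}. Placing four squares in two unused coordinates is due to Kliuchnikov, Maslov and Mosca \cite{KMM}, and Lemma \ref{lem:refl}(1) is from \cite{Kl}. The relation between lattices and rational points on flag varieties is a form of the Dani correspondence, developed in \cite{dS}, and Lemma \ref{lem:sieve} is a variant of Ekedahl's sieve \cite{Ek}.

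\section{Preliminaries}

\subsection{Conventions}

Implied constants may depend on the dimension, on $p$, and on a small parameter $\eta>0$. Dependence on anything else is indicated. An algorithm \emph{finds} an object if it does so with probability at least $1/2$; all outputs can be checked, so repetition makes failure as unlikely as we wish. A real input is read to $O(\log(1/\eps))$ digits.

We use the LLL algorithm \cite{LLL}, Smith normal forms over $\OO$, and square roots modulo a prime. We also use that a nonnegative integer can be written as a sum of four squares, that is, as $|u|^2$ with $u\in\OO^2$, in expected polynomial time, unconditionally \cite{RaS,PT}. No integer is ever factored.

\subsection{Heights and words}

The height satisfies $H(\gamma\gamma')\leq H(\gamma)H(\gamma')$ and $H(\gamma\oplus I)=H(\gamma)$.

\begin{lem}\label{lem:height}
Let $n\geq2$ and $X\geq2$.
\begin{enumerate}
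\item $|S_X|\ll X^{n-1}(\log X)^n$.
\item There is a constant $K>1$ such that if $X\geq K^2$, $\gamma\in\Gamma_p$ and $H(\gamma)>X$, then some $\sigma\in S_X$ satisfies $H(\sigma^{-1}\gamma)\leq KH(\gamma)/X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_p$ be the unitary group of $(\OO\otimes\Q_p)^n$. It contains $\Gamma_p$ as a cocompact lattice, because $U(n)$ is compact \cite[Thm.\ 5.7]{PR}. Using $(\OO\otimes\Z_p)^n$ in place of $\OO^n$ extends $H$ to a submultiplicative function on $U_p$, bounded on compact sets.

By the Cartan decomposition \cite[\S3.3]{Ti}, $U_p=\bigcup_\mu\Omega\,\mu(p)\,\Omega$, where $\Omega$ is compact and $\mu$ runs over the cocharacters of a maximal split torus. Over $\overline{\Q}_p$ the group becomes $GL_n$, and $\mu$ has weights $k_1,\ldots,k_n$. Put $|\mu|=\sum|k_j|$, which is a norm. The weights of $\mu$ on $(\OO\otimes\Q_p)^n$ are the $\pm k_j$, and those on the Lie algebra are the $k_j-k_l$. Hence
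\[
H(\mu(p))\asymp p^{|\mu|},\qquad\operatorname{vol}\left(\Omega\,\mu(p)\,\Omega\right)\ll_\Omega p^{\sum_{j<l}|k_j-k_l|}\leq p^{(n-1)|\mu|}.
\]
As $\Gamma_p$ is discrete, enlarging $\Omega$ and summing over $p^{|\mu|}\ll X$ gives (1).

For (2), write $\gamma=\omega\mu(p)\omega'$. For a large constant $K_1$, choose $s\in[0,1]$ with $p^{s|\mu|}=X/K_1$, and a cocharacter $\mu_1$ within $O(1)$ of $s\mu$. By cocompactness $\omega\mu_1(p)=\sigma\omega''$ with $\sigma\in\Gamma_p$ and $\omega''$ bounded. Then $H(\sigma)\ll X/K_1$, so $\sigma\in S_X$. Moreover $\sigma^{-1}\gamma=\omega''\cdot(\mu-\mu_1)(p)\cdot\omega'$ has height $\ll K_1H(\gamma)/X$.
\end{proof}

For fixed $X$ we find $\sigma$ by trying all of $S_X$. Iterating writes $\gamma$, in polynomial time, as a word in $S_X$ of length $\ell\leq1+\log H(\gamma)/\log(X/K)$. If $X$ is large in terms of $\eta$, then by (1)
\begin{equation}\label{eq:words}
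\ell\log|S_X|\leq(n-1+\eta)\log H(\gamma)+O_X(1).
\end{equation}

\section{Changing the denominator}

In this section we prove Theorem \ref{thm:denom}. We multiply $AC^{-1}\oplus I_2$ by a complex reflection with denominator $\beta\overline\delta$, chosen so that both $\delta$ and $\overline\delta$ cancel.

\begin{proof}[Proof of Theorem \ref{thm:denom}]
Put $\gamma_0=AC^{-1}$ and $G=C^*C=A^*A$, so that $\det G=|\delta|^2$. Let $\alpha=\pm i\beta\overline\delta$, with the sign for which $\alpha+\overline\alpha=2\beta|\im\delta|$. Let $r=(\alpha+\overline\alpha)/\nu$, which is a positive integer.

\emph{Step 1.} We find $u\in\OO^m$ and $u_0\in\OO^2$ with
\begin{equation}\label{eq:norm}
u^*\adj(G)\,u+|\delta|^2|u_0|^2=r.
\end{equation}
We have $\adj G=\adj(C)\adj(C)^*$, and $\adj(C)^*$ is invertible modulo $\delta$, since its determinant is $\overline\delta^{\,m-1}$. So no prime factor of $\delta$ divides all entries of $\adj G$. The Smith form of $\adj G$ therefore gives $v,v'\in\OO^m$ with $v'^{\,t}\adj(G)\,v\equiv r\pmod\delta$. By the Chinese remainder theorem choose
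\[
u\equiv v\pmod\delta,\qquad u\equiv\overline{v'}\pmod{\overline\delta}.
\]
The rational integer $u^*\adj(G)u-r$ is divisible by $\delta$, hence also by $\overline\delta$, and so by $|\delta|^2$.

Replacing $u$ by $u+Gx$ with $x\in\OO^m$ changes $u^*\adj(G)u$ by $|\delta|^2(x^*u+u^*x+x^*Gx)$, and so preserves this congruence. Thus we may assume that $\xi=G^{-1}u$ has entries with real and imaginary parts in $[-\frac12,\frac12]$. Then
\[
u^*\adj(G)\,u=|\delta|^2\,\xi^*G\xi\leq m|\delta|^2\|C\|^2\leq r
\]
by (\ref{eq:size}). The four-square algorithm supplies $u_0$.

\emph{Step 2.} Define
\[
w=\begin{pmatrix}\adj(C)^*u\\ \overline\delta\,u_0\end{pmatrix}\in\OO^{m+2},\qquad\rho=I-\frac{\nu\,ww^*}{\alpha},\qquad\gamma=(\gamma_0\oplus I_2)\,\rho.
\]
By (\ref{eq:norm}), $\nu|w|^2=\alpha+\overline\alpha$. So $\rho$ fixes $w^\perp$ and multiplies $w$ by $-\overline\alpha/\alpha=\delta/\overline\delta$. Hence $\rho$ is unitary, $\det\gamma=1$, and
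\[
\|\gamma-\gamma_0\oplus I_2\|=|\delta/\overline\delta-1|=2|\im\delta|/|\delta|.
\]

\emph{Step 3.} We determine the denominator of $\gamma$. Since
\[
\gamma_0\adj(C)^*=\overline\delta\,AG^{-1}=\overline\delta\,(A^*)^{-1}=\overline\delta\,\adj(A)^*/\delta,
\]
we have $(\gamma_0\oplus I_2)w=\overline\delta w'$ with $w'=(\adj(A)^*u/\delta,\ u_0)$. Therefore
\begin{equation}\label{eq:gamma}
\gamma=\gamma_0\oplus I_2\pm\frac{i\nu\,w'w^*}{\beta}.
\end{equation}
This shows the congruence modulo $\nu$. It also shows that $\gamma$ is integral at every prime of $\OO$ not dividing $\beta\delta$, and in particular at the primes dividing $\overline\delta$. Then $\gamma^*=\gamma^{-1}=\adj\gamma$ is integral at those primes too. Conjugating, $\gamma$ is integral at the primes dividing $\delta$. So its entries lie in $\OO[1/\beta]$.

Finally, if $x\in\OO^{m+2}$ and $\beta\mid w^*x$, then (\ref{eq:gamma}) shows that $\gamma x$ is integral at the primes dividing $\beta$ as well. Hence $H(\gamma)\leq|\OO/\beta|=\beta^2$.
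\end{proof}

\section{Rational approximation}\label{sec:rational}

In this section we produce regular frames from lattices. We fix $m\geq2$ and put $N=p\cdot(2m)!$.

\subsection{The split unitary group}

Let $J=\left(\begin{smallmatrix}0&I_m\\ I_m&0\end{smallmatrix}\right)$, let $U(J)\cong U(m,m)$ be its unitary group, and let
\[
\Delta=\left\{M\in U(J)\cap GL_{2m}(\OO)\,\middle|\,M\equiv I\pmod N\right\}.
\]
Elements of $\Delta$ have determinant $1$. For $(x,y)\in\CC^m\oplus\CC^m$ we write
\[
c=x+y,\qquad a=x-y,\qquad\text{so that}\qquad x^*y+y^*x=\tfrac12\left(|c|^2-|a|^2\right).
\]
The maximal isotropic subspaces are thus the graphs $\{a=gc\}$ with $g\in U(m)$.

Suppose that $\Psi^*J\Psi=\nu J$ with $\nu>0$, and let $\binom{x}{y}$ be the left half of $\Psi$. The \emph{frame of $\Psi$} is the pair $A=x-y$, $C=x+y$. It satisfies
\begin{equation}\label{eq:frame}
A^*A=C^*C,\qquad\det A=\nu^{-m}\det\Psi\cdot\overline{\det C}.
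\end{equation}
For the second identity we may assume, by scaling and continuity, that $\nu=1$ and $x$ is invertible. Then $T=yx^{-1}$ is skew-Hermitian and $\Psi=\left(\begin{smallmatrix}I&0\\ T&I\end{smallmatrix}\right)\left(\begin{smallmatrix}x&*\\ 0&(x^*)^{-1}\end{smallmatrix}\right)$, so $\det\Psi=\det x/\overline{\det x}$. Now use $A=(I-T)x$, $C=(I+T)x$ and $\overline{\det(I+T)}=\det(I-T)$.

For $\Phi\in U(J)$, the lattice $\Phi\OO^{2m}\subset\R^{4m}$ has covolume one. Denote by $\lambda(\Phi)$ the length of its shortest nonzero vector.

\begin{lem}\label{lem:basis}
Suppose that $\lambda(\Phi)\geq\kappa>0$, and let $b_1,\ldots,b_{4m}$ be an LLL-reduced $\Z$-basis of $\Phi\OO^{2m}$. Then $|b_j|\ll_\kappa1$, and there is $M\in\Delta$ such that the columns of $\Phi M$ have coordinates $O_\kappa(1)$ in this basis.
\end{lem}

\begin{proof}
The product of the $|b_j|$ is $O(1)$ and each is at least $\kappa$, so they are bounded. Let $v_j=\Phi^{-1}b_j$. Record the Gaussian integers $v_j^*Jv_l=b_j^*Jb_l$, the integer matrix of multiplication by $i$ in the basis $(v_j)$, and the residues of the $v_j$ modulo $N$. For given $\kappa$ there are finitely many possible records. Fix for each of them one basis $(v_j')$ of $\OO^{2m}$ which realizes it.

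The $\Z$-linear automorphism $M\colon v_j'\mapsto v_j$ commutes with $i$, preserves the form, and is the identity modulo $N$. So $M\in\Delta$. The coordinates of $\Phi Me_l$ in the basis $(b_j)$ are those of $e_l$ in the basis $(v_j')$, which are bounded.
\end{proof}

\subsection{Regular frames}

We need two lemmas on the values of polynomials in a box which is much smaller than their coefficients. Write $[Y]=\{1,\ldots,Y\}$. In both lemmas the implied constants depend on the number of polynomials, their degree, and the number of variables.

\begin{lem}\label{lem:small}
If $\psi\in\CC[t_1,\ldots,t_k]$ has degree at most $d$ and a coefficient of absolute value at least $b$, then $|\psi(t)|\gg bY^{-dk}$ for all but a proportion $O(1/Y)$ of $t\in[Y]^k$.
\end{lem}

\begin{proof}
Let $k=1$. If $|\psi|\leq b'$ at $d+1$ points of $[Y]$, then by Lagrange interpolation all coefficients are $O(b'Y^d)$. So there are at most $d$ exceptional points. For general $k$, specialize the variables one at a time.
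\end{proof}

\begin{lem}\label{lem:sieve}
Let $f_1,\ldots,f_r\in\Z[t_1,\ldots,t_k]$ have degree at most $d$, coefficients bounded by $B$, and greatest common divisor $1$ in this ring. Suppose that the polynomial $f_1$ is congruent to $1$ modulo every prime up to $d$. If $B$ is large and $B^\eta\leq Y\leq B$, then $\gcd(f_1(t),\ldots,f_r(t))=1$ for a proportion $\gg(\log B)^{-dk}$ of $t\in[Y]^k$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Regard the $f_j$ as polynomials in $t_1,\ldots,t_{k-1}$, and let $h_1,\ldots,h_s\in\Z[t_k]$ be all their coefficients. These have greatest common divisor $1$. So $1$ is a combination of them with multipliers in $\Q[t_k]$ of degree at most $d$. By Cramer's rule, the ideal which they generate contains an integer $R$ with $0<R\leq B^{O(1)}$.

A prime $l$ can divide all the $h_j(a)$ only if $l\mid R$, $l>d$, and $a$ lies in one of at most $d$ classes modulo $l$. Let $\omega$ be the number of prime factors of $R$, so that $\omega\ll\log B/\log\log B$. By inclusion--exclusion, the number of $a\in[Y]$ avoiding all these classes is at least
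\[
Y\prod_{j=1}^{\omega}\Big(1-\frac{d}{d+j}\Big)-(d+1)^\omega\geq\frac{Y}{(\omega+1)^d}-B^{o(1)}\gg\frac{Y}{(\log B)^d}.
\]
For these $a$, no prime divides all the specializations of the $f_j$ at $t_k=a$.

The common zero set of the $f_j$ in $\CC^k$ has codimension at least two, and $O(1)$ components by B\'ezout's theorem. The specializations have a common nonconstant factor only if one of these components lies in $\{t_k=a\}$. This excludes $O(1)$ further values. For the remaining ones apply the induction hypothesis, with $B^{O(1)}$ in place of $B$ and a smaller $\eta$.
\end{proof}

\begin{defn}
Let $\nu$ be $1$ or a prime not dividing $N$. A matrix $\Psi\in M_{2m}(\OO)$ is \emph{admissible of level $\nu$} if
\[
\Psi^*J\Psi=\nu J,\qquad\det\Psi=\nu^m,\qquad\Psi\equiv\diag(I,\nu I)\pmod N,
\]
and the $m\times2m$ matrix $(I\ I)\Psi$ has rank $m$ modulo every prime of $\OO$ dividing $\nu$.
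\end{defn}

The admissible matrices of level $1$ are the elements of $\Delta$, and right multiplication by $\Delta$ preserves admissibility. For $t\in\R^{m^2}$ let $Z(t)$ be $N$ times the skew-Hermitian matrix with real coordinates $t$, and put
\[
E(t)=\begin{pmatrix}I&0\\ Z(t)&I\end{pmatrix}.
\]
Then $E(t)\in\Delta$ for integral $t$. As $t$ ranges over $\R^{m^2}$, the left half of $E(t)$ spans the graphs of all unitary matrices without eigenvalue $-1$, by the Cayley transform. Consequently:
\begin{equation}\label{eq:dense}
\begin{gathered}
\text{for any }\Phi\in U(J),\text{ the spans of the left halves of the }\Phi E(t),\ t\in\R^{m^2},\\
\text{are dense among the maximal isotropic subspaces.}
\end{gathered}
\end{equation}

\begin{prop}\label{prop:regular}
Let $\Psi$ be admissible with entries bounded by $B$, where $B$ is large and $B^\eta\leq Y\leq B$. Let $(A_t,C_t)$ be the frame of $\Psi E(t)$, and $\delta(t)=\det C_t$.
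\begin{enumerate}
\item The polynomial $\delta\in\OO[t]$ is congruent to $1$ modulo $N$, and is nonzero modulo every prime of $\OO$.
\item The frame is regular for a proportion $\gg(\log B)^{-2m^3}$ of $t\in[Y]^{m^2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $(I\ I)\Psi=(C\ D)$, so that $C_t=C+DZ(t)$. From $\Psi J\Psi^*=\nu J$ we get
\begin{equation}\label{eq:CD}
CD^*+DC^*=2\nu I.
\end{equation}

\emph{(1)} The congruence is clear. Modulo a prime not dividing $N$, the matrix $(C\ D)$ has rank $m$, by (\ref{eq:CD}) or by admissibility. The entries of $Z(t)$ are independent linear forms in $t$ modulo this prime. So $C+DZ(t)$ is invertible for some $t$ over the algebraic closure of the residue field.

\emph{(2)} By (\ref{eq:CD}), $D$ is invertible over $\CC$, and $W=D^{-1}C$ satisfies $W+W^*\neq0$. Let $\overline\delta$ be the polynomial with conjugate coefficients. Up to nonzero constants,
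\[
\delta=\det(Z+W),\qquad\overline\delta=\det(Z-W^*).
\]
Both are translates of the generic determinant, so they are irreducible over $\CC$. They are not proportional, as their unique zeros of multiplicity $m$ are $-W\neq W^*$. Thus $f=\delta\overline\delta\in\Z[t]$ is squarefree, and by (1) it is primitive and congruent to $1$ modulo $(2m)!$. So Lemma \ref{lem:sieve} applies to $f$ and its partial derivatives, with $d=2m$ and $k=m^2$.

Let $t$ be a point where their values are coprime. A prime dividing both $\delta(t)$ and $\overline\delta(t)$ would divide $f(t)$ and $\nabla f(t)$. So would a prime dividing $\adj C_t$, since it would divide $\delta(t)$ and $\nabla\delta(t)$. Together with (\ref{eq:frame}), this shows that the frame is regular.
\end{proof}

\subsection{Non-divergence}

Here we allow $m\geq1$. For $g\in U(m)$ and $0<\eps\leq1$ define $\Phi_{g,\eps}\in U(J)$ by
\begin{equation}\label{eq:Phi}
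\Phi_{g,\eps}(x,y)=\left(\eps^{1/2}\,\frac{c+g^{-1}a}{2},\ \ \eps^{-1/2}\,\frac{c-g^{-1}a}{2}\right),
\end{equation}
and put $\lambda(g,\eps)=\lambda(\Phi_{g,\eps})$. Note that $\lambda(g\oplus g',\eps)=\min(\lambda(g,\eps),\lambda(g',\eps))$. Changing $g$ by $O(\eps)$ multiplies $\Phi_{g,\eps}$ on the left by a bounded element of $U(J)$, so finite precision in $g$ does no harm.

We use the following case of the theorem of Kleinbock and Margulis \cite[Prop.\ 3.2 and Thm.\ 5.2]{KM}. \emph{Let $h\colon\R\to GL_k(\R)$ have entries of degree at most one, and suppose that $\sup_{|\tau|\leq1}|h(\tau)v|\geq1$ for all $0\neq v\in\bigwedge^j\Z^k$ and $1\leq j\leq k$. Then the $\tau\in[-1,1]$ for which $h(\tau)\Z^k$ has a nonzero vector shorter than $\kappa$ form a set of measure $O_k(\kappa^{1/k})$.}

\begin{prop}\label{prop:nondiv}
Uniformly in $g\in U(m)$ and $\eps\in(0,1]$, the set of $\theta\in[0,2\pi]$ with $\lambda(e^{i\theta}g,\eps)<\kappa$ has measure $O(\kappa^{1/(4m)})$.
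\end{prop}

\begin{proof}
Write $e^{i\theta}=\frac{1+i\tau}{1-i\tau}$ and $h(\tau)=(1+i\tau)\Phi_{e^{i\theta}g,\eps}\in GL_{4m}(\R)$. By (\ref{eq:Phi}), $h$ has degree one in $\tau$. Let $\Lambda=\diag(\eps^{1/2}I,\eps^{-1/2}I)$ and $\Phi_0=\Phi_{ig,1}$. The maps $\Phi_0$ and $J$ are Euclidean isometries, and
\[
\Phi_{ig,\eps}=\Lambda\Phi_0,\qquad\Phi_{-ig,\eps}=J\Lambda^{-1}\Phi_0.
\]
Since $\Lambda$ is self-adjoint on every exterior power, Cauchy--Schwarz gives for $0\neq v\in\bigwedge^j\Z^{4m}$
\[
|h(1)v|\cdot|h(-1)v|\geq|\Lambda\Phi_0v|\cdot|\Lambda^{-1}\Phi_0v|\geq|v|^2\geq1.
\]
So the theorem applies. The interval $|\tau|\leq1$ covers half of the circle, and replacing $g$ by $-g$ covers the other half.
\end{proof}

\section{Approximation with two spare coordinates}\label{sec:spare}

We now combine \S\ref{sec:rational} with Theorem \ref{thm:denom}. In this section $\Gamma_p$ is taken in dimension $m+2$.

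\subsection{The archimedean place}

\begin{prop}\label{prop:real}
Let $m\geq2$ and $\eta>0$. There is an algorithm with input $g\in SU(m)$ and $\eps$, running in expected time polynomial in $\log(1/\eps)$, with the following property. For every $\kappa>0$, if $\lambda(g,\eps)\geq\kappa$ then with probability $1-o_\kappa(1)$ as $\eps\to0$ it returns $\gamma\in\Gamma_p$ with
\[
\|\gamma-g\oplus I_2\|\leq\eps^{1-\eta},\qquad H(\gamma)\leq\eps^{-(m+4+\eta)}.
\]
\end{prop}

\begin{proof}
Let $\Phi=\Phi_{g,\eps}$, and compute an LLL-reduced basis of $\Phi\OO^{2m}$. Run over all $2m$-tuples of lattice vectors whose coordinates are at most $\log(1/\eps)$ in absolute value. Among the tuples of the form $\Phi M$ with $M\in\Delta$, take one whose largest coordinate is smallest. By Lemma \ref{lem:basis} this succeeds for small $\eps$, and gives $\|\Phi M\|\ll_\kappa1$. In particular $\|M\|\leq1/\eps$.

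Let $Y=\lceil\eps^{-\eta'}\rceil$, with $\eta'>0$ small in terms of $m$ and $\eta$. Pick $t\in[Y]^{m^2}$ at random. Let $(A,C)$ be the frame of $ME(t)$, and $\binom PQ$ the left half of $\Phi ME(t)$. Then $\|P\|,\|Q\|\ll_\kappa Y$, and by (\ref{eq:Phi})
\begin{equation}\label{eq:PQ}
C=\eps^{-1/2}(P+\eps Q),\qquad g^{-1}A=\eps^{-1/2}(P-\eps Q).
\end{equation}

Consider the polynomial $\psi(t)=\det P\cdot\tr(Q\adj P)$. It is nonzero by (\ref{eq:dense}), because the conditions $\det P\neq0$ and $\tr(QP^{-1})\neq0$ define a nonempty open set of maximal isotropic subspaces. This holds with any element of $U(J)$ in place of $\Phi M$. By compactness, $\psi$ has a coefficient of size $\gg_\kappa1$. By Lemma \ref{lem:small} and Proposition \ref{prop:regular}, with probability $\gg(\log(1/\eps))^{-2m^3}$ the frame is regular and $|\psi(t)|\geq Y^{-O(1)}$. Here and below the exponents $O(1)$ depend only on $m$, and $\eps$ is small in terms of $\kappa$.

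For such $t$, the matrix $T=QP^{-1}$ satisfies $\|T\|\leq Y^{O(1)}$ and $|\tr T|\geq Y^{-O(1)}$. By (\ref{eq:PQ}),
\[
g^{-1}AC^{-1}=(I-\eps T)(I+\eps T)^{-1}.
\]
So $\|AC^{-1}-g\|\leq\eps Y^{O(1)}$. Since $\det g=1$, taking determinants gives $\overline\delta/\delta=1-2\eps\tr T+O(\eps^2\|T\|^2)$, and hence
\[
\eps Y^{-O(1)}\leq\frac{2|\im\delta|}{|\delta|}\leq\eps Y^{O(1)}.
\]
Also $\|C\|\leq\eps^{-1/2}Y^{O(1)}$ and $|\delta|\leq\|C\|^m$. So the least power $\beta$ of $p$ which satisfies (\ref{eq:size}) with $\nu=1$ obeys
\[
\beta\leq\eps^{-m/2}\cdot\eps^{-1}\cdot\eps^{-1}\cdot Y^{O(1)}.
\]
It is coprime to $|\delta|^2$, as $\delta\equiv1\pmod p$. Theorem \ref{thm:denom} gives $\gamma$ with $H(\gamma)\leq\eps^{-(m+4)}Y^{O(1)}$ and $\|\gamma-g\oplus I_2\|\leq\eps Y^{O(1)}$, as required.

The algorithm tries $\lceil\log(1/\eps)\rceil^{2m^3+1}$ values of $t$, and tests for each whether the frame is regular and the resulting bounds hold. It does not need to know $\kappa$.
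\end{proof}

\begin{rem}
Let $g\in U(n-3)$ be arbitrary, and choose $z$ so that $e^{i\theta}g\oplus z$ has determinant one. By Proposition \ref{prop:nondiv}, Proposition \ref{prop:real} applies to this matrix for most $\theta$. So with three spare levels, the exponent $n+50$ of Theorem \ref{thm:main}(2) improves to $n+2+\eta$.
\end{rem}

\subsection{Finite places}

Write $G_q^{(m)}$ for the group $G_q$ in dimension $m$.

\begin{prop}\label{prop:modq}
Let $m\geq3$ and $\eta>0$. There is an algorithm, running in expected time polynomial in $\log q$, which for uniformly random $g\in G_q^{(m)}$ returns, with probability $1-o(1)$ as $q\to\infty$, an element $\gamma\in\Gamma_p$ with
\[
\gamma\equiv g\oplus I_2\pmod q,\qquad H(\gamma)\leq q^{m+4+\eta}.
\]
\end{prop}

\begin{proof}
Let $q>N$, and let $L=\{(x,y)\in\OO^{2m}\mid a\equiv gc\pmod q\}$, which has index $q^{2m}$. The matrix $\frac12\left(\begin{smallmatrix}I+g&I-g\\ I-g&I+g\end{smallmatrix}\right)$ over $\OO/q$ preserves $J$ and has determinant $1$. By strong approximation for $SU(J)$ \cite[Thm.\ 7.12]{PR}, it is the reduction of some $M_0\in\Delta$. Then $\Psi_0=M_0\diag(I,qI)$ is admissible of level $q$. Its columns lie in $L$, so $L=\Psi_0\OO^{2m}$ by comparing indices. Put $\Phi=q^{-1/2}\Psi_0\in U(J)$. The algorithm computes $L$, but not $\Psi_0$.

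Suppose that $\lambda(\Phi)<\kappa\leq\frac12$. Then there are $a\equiv gc\pmod q$ with $0<|a|^2+|c|^2<2\kappa^2q$. Their norms are congruent modulo $q$, hence equal, and nonzero modulo $q$. A positive integer $k$ has $O(k^{m-1})$ representations as a sum of $2m\geq6$ squares, so there are $O((\kappa^2q)^{2m-1})$ such pairs of equal norm. The group $G_q^{(m)}$ is transitive on the $\asymp q^{2m-1}$ vectors of each nonzero norm. Thus $\lambda(\Phi)<\kappa$ has probability $O(\kappa^{4m-2})$, and it suffices to succeed when $\lambda(\Phi)\geq\kappa$, for each fixed $\kappa$.

As in Proposition \ref{prop:real}, a search justified by Lemma \ref{lem:basis} finds an admissible $\Psi$ of level $q$, with columns in $L$ and $\|\Psi\|\ll_\kappa q^{1/2}$. Let $Y=\lceil q^{\eta'}\rceil$ with $\eta'$ small, and let $(A,C)$ be the frame of $\Psi E(t)$ for random $t\in[Y]^{m^2}$. Then $A\equiv gC\pmod q$ and $\|C\|\ll_\kappa q^{1/2}Y$. Taking determinants gives $\overline\delta\equiv\delta\pmod q$, so $q\mid\im\delta$.

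By (\ref{eq:dense}), $\det(AC^{-1})=\overline\delta/\delta$ is not constant in $t$, so the polynomial $q^{-m/2}\im\delta(t)$ is nonzero. By compactness it has a coefficient of size $\gg_\kappa1$. By Proposition \ref{prop:regular}(1), the polynomial $|\delta(t)|^2$ is nonzero modulo $q$. Lemma \ref{lem:small} and the Schwartz--Zippel lemma show that, outside a proportion $O(1/Y)$ of $t$,
\[
|\im\delta|\geq q^{m/2}Y^{-O(1)},\qquad q\nmid|\delta|^2.
\]
By Proposition \ref{prop:regular}(2), with probability $1-o_\kappa(1)$ one of $\lceil\log q\rceil^{2m^3+1}$ trials gives a regular frame with these properties. Theorem \ref{thm:denom} applies to it with $\nu=q$ and a power $\beta\leq q^{m/2+2}Y^{O(1)}$ of $p$.
\end{proof}

\section{Gates and Cayley graphs}\label{sec:final}

In this section we remove the spare coordinates and prove the theorems of the introduction. We return to dimension $n\geq5$.

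\subsection{Reflections}

Write $R_\xi=I-2\xi\xi^*/|\xi|^2$, over $\CC$ or over $\OO/q$, whenever $|\xi|^2\neq0$. Call $R_\xi$ \emph{sparse} if at least two coordinates of $\xi$ vanish.

\begin{lem}\label{lem:refl}
Given a sparse reflection $R$, one can find in expected polynomial time $\gamma\in\Gamma_p$ such that:
\begin{enumerate}
\item if $R$ is complex, $\|\gamma-R\|\ll\eps$ and $H(\gamma)\ll\eps^{-8}$;
\item if $R$ is defined over $\OO/q$ with $q\nmid2p$, then $\gamma\equiv R\pmod q$ and $H(\gamma)\ll q^8$.
\end{enumerate}
\end{lem}

\begin{proof}
We take $\gamma=R_y$, where $y\in\OO^n$ and $|y|^2=\beta$ is a power of $p$. Then $H(\gamma)\leq\beta^2$, since $\gamma x$ is integral when $x\in\OO^n$ and $\beta\mid y^*x$.

\emph{(1)} Let $|\xi|=1$ and $\beta\asymp\eps^{-4}$. Round the real coordinates of $\sqrt\beta\,\xi$ towards zero, getting $y'$ with $0\leq\beta-|y'|^2\ll\sqrt\beta$. Write this difference as $|u_0|^2$, and put $u_0\in\OO^2$ in the two vanishing coordinates. Then $|y/\sqrt\beta-\xi|\ll\beta^{-1/4}\ll\eps$.

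\emph{(2)} Take $2nq^4\leq\beta\ll q^4$. The norm maps $(\OO/q)^\times$ onto $\F_q^\times$, so we can scale $\xi$ to have norm $\beta$. By Hensel's lemma, lift it to $y'$ with real coordinates in $[0,q^2)$, the same two vanishing coordinates, and $|y'|^2\equiv\beta\pmod{q^2}$. Write $\beta-|y'|^2=q^2|u_0|^2$, and put $qu_0$ in those two coordinates.
\end{proof}

\subsection{Approximation in $PU(n)$}

For $v\in\CC^n$ and a set of indices $F$, let $v_F$ be the projection of $v$ to the coordinates in $F$. For $j\in F$, the reflection in $v_F+|v_F|\frac{v_j}{|v_j|}e_j$ sends $v_F$ to a multiple of $e_j$, and fixes $v-v_F$. We say that it \emph{gathers $F$ at $j$}. It is sparse if $|F|\leq n-2$. Where $v_j\neq0$, it is a smooth function of the line $\CC v$. If $v_j=0$ we replace $v_j/|v_j|$ by $1$, and if $v_F=0$ we use $R_{e_j}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lift $g$ to a unitary matrix of determinant $-1$. Multiply it on the left by five sparse reflections $R_1,\ldots,R_5$, as follows.
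\begin{itemize}
\item In column $n$, gather $\{1,2,n\}$ at $n$, and then $\{3,\ldots,n\}$ at $n$.
\item In column $n-1$, gather $\{1,2,n-1\}$ at $n-1$, and then $\{3,\ldots,n-1\}$ at $n-1$.
\item In column $n-2$, gather $\{1,\ldots,n-2\}$ at $n-2$.
\end{itemize}
We obtain $R_5\cdots R_1g=g'\oplus\diag(z_1,z_2,z_3)\in SU(n)$ with $g'\in U(n-3)$. Put $z=(\det g')^{-1}$ and
\[
D_\theta=\diag\left(e^{i\theta},\ldots,e^{i\theta},e^{-i(n-1)\theta}\right).
\]
Then
\begin{equation}\label{eq:decomp}
gD_\theta=R_1\cdots R_5\cdot\left(g_1(\theta)\oplus I_2\right)\cdot\left(I_{n-3}\oplus g_2(\theta)\right),
\end{equation}
where
\begin{align*}
g_1(\theta)&=e^{i\theta}g'\oplus ze^{-i(n-3)\theta}\in SU(n-2),\\
g_2(\theta)&=\diag\left(z^{-1}z_1e^{i(n-2)\theta},\ z_2e^{i\theta},\ z_3e^{-i(n-1)\theta}\right)\in SU(3).
\end{align*}
Each of the five diagonal blocks is a fixed matrix times $e^{ik\theta}$ with $k\neq0$. By Proposition \ref{prop:nondiv}, for every $g$ we have
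\begin{equation}\label{eq:good}
\lambda(g_1(\theta),\eps)\geq\kappa,\qquad\lambda(g_2(\theta),\eps)\geq\kappa
\end{equation}
outside a set of $\theta$ of measure $O(\kappa^{1/(4n)})$.

When (\ref{eq:good}) holds, approximate the reflections by Lemma \ref{lem:refl}(1), and the last two factors of (\ref{eq:decomp}) by Proposition \ref{prop:real}. For $g_2(\theta)$ the first two coordinates serve as the spare ones. The product $\gamma$ of the seven approximations satisfies
\begin{equation}\label{eq:total}
\|\gamma-gD_\theta\|\ll\eps^{1-\eta},\qquad H(\gamma)\ll\eps^{-40}\cdot\eps^{-(n+2+\eta)}\cdot\eps^{-(7+\eta)}=\eps^{-(n+49+2\eta)}.
\end{equation}
We run all of this with $\eps^{1+2\eta}$ in place of $\eps$. For $\eta$ small in terms of $n$, and small $\eps$, the error is then at most $\eps/2$ and the height at most $\eps^{-(n+50)}$.

\emph{(2)} First replace $g$ by a very close matrix with algebraic entries of bounded degree, so that the reflections can be computed exactly. Choose $\theta$ at random. For a small constant $\kappa$, (\ref{eq:good}) holds with probability at least $0.9$. In $PU(n)$ we have $D_\theta=\diag(1,\ldots,1,e^{-in\theta})$, which gives the claim.

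\emph{(3)} Write $g=(gD_\theta)\cdot D_{-\theta}$. Apply the procedure of (2) to $(g,\theta)$ and to $(I,-\theta)$, with the same random $\theta$, and multiply the results.

\emph{(1)} Here we take $\theta=0$. On an open set of full measure in $\{\det g=-1\}$, the reflections $R_j$ are smooth functions of the lines spanned by the last three columns. So they do not change when $g$ is replaced by $gD_\theta$, and (\ref{eq:good}) for $(gD_\theta,0)$ is the same as (\ref{eq:good}) for $(g,\theta)$. Haar measure is invariant under $g\mapsto gD_\theta$. By Fubini's theorem, (\ref{eq:good}) holds at $\theta=0$ outside a set of $g$ of measure $O(\kappa^{1/(4n)})$.

Discard a further set of measure $\kappa$, so that $g$ lies in a compact subset of the above open set. There the decomposition is Lipschitz in $g$, so for small $\eps$ it can be computed to the precision needed. The algorithm does not depend on $\kappa$, and $\kappa$ is arbitrary. Hence the measure of the exceptional set tends to $0$.
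\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gates}]
Note that $(1+\frac{70}{n})(n^2-1)>(n-1)(n+71)$. So (1) follows from Theorem \ref{thm:main}(1) and (\ref{eq:words}).

For (2), let $X'=X^{(n-1)/3}$. Let $S$ consist of $S_X$, together with all elements of $S_{X'}$ which act on four coordinates and fix the others. By Lemma \ref{lem:height}(1) in dimensions $n$ and $4$, as $X\to\infty$,
\[
\log|S|\leq(n-1+o(1))\log X=(3+o(1))\log X'.
\]
So for large $X$, (\ref{eq:words}) holds with $|S|$ on the left, both in dimension $n$ and in dimension $4$.

Write $g=(gD_\theta)\cdot D_{-\theta}$ with $\theta$ random. By (\ref{eq:total}), the first factor contributes at most $(n-1+\eta)(n+50)\log(1/\eps)+O_X(1)$ to $\ell\log|S|$. The second is a product of $n-1$ copies of $\diag(e^{-i\theta},e^{i\theta})$, acting on the coordinates $(j,n)$ for $j<n$. By Propositions \ref{prop:nondiv} and \ref{prop:real} with $m=2$, for most $\theta$ each copy is approximated within $\eps/2n$ by an element of height at most $\eps^{-(6+\eta)}$ acting on four coordinates. These contribute at most $(n-1)(3+\eta)(6+\eta)\log(1/\eps)+O_X(1)$. For small $\eta$ and $\eps$ the total is below $(n-1)(n+69)\log(1/\eps)$.
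\end{proof}

\subsection{Navigation modulo $q$}

\begin{lem}\label{lem:two}
Let $q$ be a large prime and $k\geq3$. Given $v,w\in(\OO/q)^k$ with $|v|^2=|w|^2=r\neq0$, one can find in expected polynomial time two reflections whose product takes $v$ to $w$.
\end{lem}

\begin{proof}
If $|u|^2=r$ and $v^*u\in\F_q\setminus\{r\}$, then $|v-u|^2=2(r-v^*u)\neq0$ and $R_{v-u}$ interchanges $v$ and $u$. So we need such a $u$ which also satisfies $w^*u\in\F_q\setminus\{r\}$.

Regard $(\OO/q)^k$ as a nondegenerate quadratic space of dimension $2k\geq6$ over $\F_q$. The conditions $v^*u,w^*u\in\F_q$ define a subspace $W$ of codimension at most two, on which the form has rank at least two. The quadric $|u|^2=r$ in $W$ is therefore absolutely irreducible, and has $\gg q^{\dim W-1}$ points. Only $O(q^{\dim W-2})$ of them have $v^*u=r$ or $w^*u=r$. A suitable $u$ is found by intersecting the quadric with random lines.
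\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $g\in G_q$ be uniformly random, with last column $v$, and let $F=\{1,2,n\}$. With probability $1-O(1/q)$ we have $|v_F|^2\neq0$. By Lemma \ref{lem:two}, two reflections supported on $F$ take $v_F$ to a multiple of $e_n$. Two more, supported on $\{3,\ldots,n\}$, take the resulting column to $e_n$. These four sparse reflections depend on $g$ only through $v$, so multiplying $g$ by them gives a uniformly random element of $G_q^{(n-1)}$.

Repeat this for column $n-1$, with the sets $\{1,2,n-1\}$ and $\{2,\ldots,n-1\}$. We obtain $g=R_1\cdots R_8\cdot(g'\oplus I_2)$, where the $R_j$ are sparse and $g'$ is uniform in $G_q^{(n-2)}$. By Lemma \ref{lem:refl}(2) and Proposition \ref{prop:modq}, with probability $1-o(1)$ we find a lift $\gamma$ of $g$ with
\[
H(\gamma)\ll q^{64}\cdot q^{n+2+\eta}.
\]
This is at most $q^{n+67}$ for large $q$. By Markov's inequality, the probability of success is at least $1/2$ for all but a proportion $o(1)$ of the inputs $g$. The statement on paths follows from (\ref{eq:words}) and $|G_q|\asymp q^{n^2-1}$.
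\end{proof}

\end{document}
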